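\documentclass[11pt]{amsart}

\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tJ}{\tilde{J}}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\epsilon}{\varepsilon}

\title[One-dimensional wave maps with rough data]{Global well-posedness of one-dimensional wave maps \\ in the full subcritical range}
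\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Wave maps from $\R^{1+1}$ into an arbitrary compact Riemannian manifold are shown to be globally well-posed in $H^s \times H^{s-1}$ for every $s \in (\frac12,1)$, with polynomial bounds. This covers all subcritical exponents below the energy space and improves a theorem of Keel and Tao, which requires $s > \frac34$ and a sphere as the target. The equation is treated as a differential equation with path-dependent coefficients on a space of controlled paths, and an interaction estimate in $p$-variation replaces the conservation of energy. The same estimate yields a deterministic criterion for global existence with rough path data, which holds almost surely for every continuous semimartingale.
\end{abstract}

\maketitle

\section{Introduction}

Wave maps generalize the linear wave equation to fields with values in a Riemannian manifold. In one space dimension, all smooth solutions and all solutions of finite energy are global, see \cite{Gu1980, Shatah1998}. Much less is known when the energy is infinite. Local well-posedness in $H^s \times H^{s-1}$ holds for every $s > \frac12$, by the work of Machihara, Nakanishi and Tsugawa~\cite{Machihara2010}, and $s = \frac12$ is the scaling exponent, at which ill-posedness sets in~\cite{Nakanishi1999, Tao2000}. Global well-posedness below the energy space was proven in 1998 by Keel and Tao~\cite{Keel1998}, for $s > \frac34$ and maps into a sphere. To the best of our knowledge their result has not been improved, leaving open the range $\frac12 < s \leq \frac34$ for spheres and the range $\frac12 < s < 1$ for general targets.

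Rough path theory~\cite{Lyons1998, Gubinelli2004} measures the size of a signal by its $p$-variation, a quantity that is invariant under reparametrization. Kwossek, Neuenkirch and Pr\"omel~\cite{Kwossek2024} use it to solve equations with memory. They regard a path-dependent coefficient as an operator on controlled paths, find a fixed point where the signal has small $p$-variation, and continue along a partition adapted to the signal. They also treat a martingale jointly with its delayed version, by taking the lagging copy as an It\^o integrand and recovering the anticipating integral from an algebraic identity. We carry both ideas over to a hyperbolic equation, in which the memory comes from the finite speed of propagation.

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq: WM}
	D_t \partial_t \phi = D_x \partial_x \phi, \qquad (\phi, \partial_t \phi)|_{t=0} = (\phi_0,\phi_1),
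\end{equation}
for maps $\phi \colon \R^{1+1} \to \cM$. Here $\cM$ is a smooth compact Riemannian manifold without boundary and $D$ is the covariant derivative. We prove that~\eqref{eq: WM} is globally well-posed in $H^s \times H^{s-1}$ for every such $\cM$ and every $s \in (\frac12,1)$, and that the $H^{s-1}$-norm of $(\partial_x \phi, \partial_t \phi)$ grows at most like $|t|^{(1-s)/(2s-1)}$, see Theorem~\ref{thm: Sobolev}.

The mechanism is as follows. The data define two signals $X$ and $Y$, which travel in opposite directions. When a piece of $X$ crosses a piece of $Y$, its increments are rotated. A constant rotation does not change the $p$-variation, and the rotation differs from a constant one only by the holonomy of a small rectangle. If both pieces have size~$\epsilon$, the size of each therefore grows by a factor of at most $1 + C\epsilon^2$. Hence the solution stays under control as long as the data can be cut into at most $c\,\epsilon^{-2}$ pieces of size $\epsilon$. Data in $H^s$ need only $O(\epsilon^{-1/s})$ pieces, which suffices precisely when $s > \frac12$. Moreover, very small pieces keep their size almost exactly. This allows us to include rough paths for which the number of pieces is of the borderline order $\epsilon^{-2}$, see Theorem~\ref{thm: continuity}.

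Several ingredients have precedents. Our estimate is a rough version of the pointwise conservation laws which give global existence for data with integrable derivatives in~\cite{Keel1998}. As in that paper, it is used as an almost conservation law at a small scale. Summing interaction estimates over a grid goes back to Glimm~\cite{Glimm1965}. The description of the solution by modulated left- and right-moving waves is that of Bringmann, L\"uhrmann and Staffilani~\cite{Bringmann2024}. Paths controlled in two variables appear in~\cite{Chouk2014, Gerasimovics2019, Cass2023}, and the count of pieces of a given size is a standard tool since~\cite{Cass2013}.

At the borderline regularity, the existing results known to us concern Brownian data. Local well-posedness for compact targets is proven in~\cite{Bringmann2024}. Global fields with values in spheres are obtained in~\cite{Brzezniak2022} as accumulation points of a discretization, and global well-posedness for compact Lie groups is proven in~\cite{Bringmann2023}. The last two works rely on an invariant measure. Our criterion concerns a single path, and we verify it for every continuous semimartingale, whatever its law. At time $t$ the solution is driven by the data together with their version delayed by $2t$, and we identify its velocity by the device of~\cite{Kwossek2024}, see Theorem~\ref{thm: semimartingale}.

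\medskip

\noindent \textbf{Organization of the paper:} Section~\ref{sec: global} contains the interaction estimate and the global theory for rough path data. Sobolev data are treated in Section~\ref{sec: Sobolev} and semimartingale data in Section~\ref{sec: semimartingale}. Two lemmas on controlled paths are proven in Appendix~\ref{sec: appendix}.

\section{Global existence and continuity}\label{sec: global}

We first fix the notation from rough path theory, for which we refer to~\cite{Friz2020, Friz2010}. All estimates are proven for smooth solutions, and rough solutions are obtained as their limits.

\subsection{Essentials on rough path theory}

Fix $p \in (2,3)$ and a compact interval $I$. Vectors, matrices and tensors carry their Euclidean norms. Unless indicated otherwise, constants depend only on $p$ and $\cM$, and in particular not on $I$. We write $Z_{x,y} := Z_y - Z_x$ for the increments of a path $Z$. Its $q$-variation and its oscillation on an interval $J$ are denoted by $\|Z\|_{q,J}$ and $\osc_J Z$.

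The \emph{lift} of a smooth path $Z$ is $\bZ = (Z,\ZZ)$, with $\ZZ_{x,y} := \int_x^y Z_{x,r} \otimes \d Z_r$. Its \emph{size} on $J$ is
\begin{equation*}
	\|\bZ\|_J := \bigg( \sup_{\mathcal{P}} \sum_{[x,y] \in \mathcal{P}} \big( |Z_{x,y}|^p + |\ZZ_{x,y}|^{\frac p2} \big) \bigg)^{\frac1p},
\end{equation*}
where $\mathcal{P}$ ranges over the partitions of $J$. The size is homogeneous under dilations of $Z$ and invariant under rotations. Applied to differences, the same expression defines convergence in $p$-variation, and a \emph{geometric rough path} is a limit of lifts of smooth paths. Its \emph{control} $w(x,y) := \|\bZ\|_{[x,y]}^p$ is continuous and superadditive. If $\bZ^k \to \bZ$, then $\|\bZ^k\|_J \to \|\bZ\|_J$ uniformly in $J \subset I$. In particular, the controls are then \emph{equicontinuous}, by which we mean that $\sup_k w^k(x,y) \to 0$ uniformly as $y - x \to 0$.

Let $N_\epsilon(\bZ,J)$ be the least number of intervals in a partition of $J$ into intervals of size at most $\epsilon$. By superadditivity, $N_\epsilon(\bZ,J) \leq 1 + \epsilon^{-p} \|\bZ\|_J^p$. For $q < 2$ we will use Young's inequality
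\begin{equation}\label{eq: Young}
	\Big| \int_x^y L \dd Z - L_x Z_{x,y} \Big| \leq C_q \|L\|_{q,[x,y]} \|Z\|_{q,[x,y]},
\end{equation}
which implies that
\begin{equation}\label{eq: Young count}
	\|\bZ\|_J \leq C_q \|Z\|_{q,J} \qquad \text{and} \qquad N_\epsilon(\bZ,J) \leq 1 + C_q\, \epsilon^{-q} \|Z\|_{q,J}^q.
\end{equation}

Let $Z$ be smooth with $\|\bZ\|_J \leq 1$, and let $B$ be a Banach space. The space $\cV_Z(J;B)$ of \emph{controlled paths} consists of the pairs $(g,g')$ for which there is a constant $K$ such that
\begin{equation*}
	|g_x|, |g'_x| \leq K, \qquad |g'_{x,y}| \leq K w(x,y)^{\frac1p}, \qquad |g_{x,y} - g'_x Z_{x,y}| \leq K w(x,y)^{\frac2p}
\end{equation*}
for all $x \leq y$ in $J$. The least such $K$ is a complete norm $\|g\|$, and the sewing lemma gives
\begin{equation}\label{eq: sewing}
	\Big| \int_x^y g \dd Z - g_x Z_{x,y} - g'_x \ZZ_{x,y} \Big| \leq C \|g\| \, w(x,y)^{\frac3p}.
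\end{equation}
Given two such paths $X$ on $J$ and $Y$ on $J'$, we set
\begin{equation*}
	\cW_{X,Y} := \cV_X(J; \cV_Y(J';\R)),
\end{equation*}
and we treat vector-valued functions componentwise. An element of $\cW_{X,Y}$ is a function $g(u,v)$ together with its Gubinelli derivatives $g^1$ in $u$, $g^2$ in $v$, and $g^{12}$ in both variables. The calculus on this space is given in Lemma~\ref{lemma: calculus}.

\subsection{Wave maps as functional differential equations}

We embed $\cM$ isometrically into $\R^N$ and set $d := \dim \cM$. A \emph{frame} $e$ consists of a point $\pi e \in \cM$ and an isometry $\R^d \to T_{\pi e}\cM$, which is also denoted by $e$. The frames form a compact submanifold of $\R^N \times \R^{N \times d}$. Let $(\mathbf{e}_i)$ be the standard basis of $\R^d$ and $R$ the curvature tensor. For frames $e,e'$ at the same point and $\xi \in \R^d$, let $f(e,e')\xi$ be the horizontal lift to $e$ of the vector $e'\xi$, and let
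\begin{equation*}
	h_i(e,e')\xi := e^{-1} R(e'\xi, e\,\mathbf{e}_i)\, e \in \R^{d \times d}.
\end{equation*}
We extend $f$ and $h_i$ to smooth, compactly supported functions on the ambient space. Note that $e^{-1}e' = e^\top e'$ is a polynomial.

We regard $\phi$ as a function of the null coordinates $u = x+t$ and $v = x-t$, and we write $\phi[t](x) := \phi(x+t,x-t)$. Equation~\eqref{eq: WM} then reads $D_u \partial_v \phi = D_v \partial_u \phi = 0$. Smooth data on $I$ determine a unique smooth solution on the whole square $I \times I$, see~\cite{Gu1980, Shatah1998}.

Let $U$ be a parallel frame along $\phi_0$, and define $Z = (X,Y)$ by
\begin{equation}\label{eq: signals}
	\dot X := \tfrac12 U^{-1}(\partial_x \phi_0 + \phi_1), \qquad \dot Y := \tfrac12 U^{-1}(\partial_x \phi_0 - \phi_1).
\end{equation}
The pair $(e,Z)$, with $e := U(\min I)$, determines the data, since $\dot U = f(U,U)(\dot X + \dot Y)$. Every frame $e$ and every smooth path $Z$ arise in this way.

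Let $E(u,v)$ be the parallel transport of $U(u)$ along $v \mapsto \phi(u,v)$, starting from $v = u$. Likewise, let $F(u,v)$ be the parallel transport of $U(v)$ along $u \mapsto \phi(u,v)$, starting from $u = v$. The equation says that $\partial_u \phi$ is parallel in $v$ and that $\partial_v \phi$ is parallel in $u$. Hence
\begin{equation}\label{eq: modulation}
	\partial_u \phi = E \dot X(u), \qquad \partial_v \phi = F \dot Y(v),
\end{equation}
and
\begin{equation}\label{eq: system}
	E(u,v) = U(u) + \int_u^v f(E,F)(u,r) \dd Y_r, \qquad F(u,v) = U(v) + \int_v^u f(F,E)(r,v) \dd X_r.
\end{equation}
Thus $u \mapsto F(u,\cdot)$ solves an equation driven by $X$, whose coefficient is a functional of the whole path $F(u,\cdot)$, and this path is in turn controlled by $Y$.

On the diagonal we have $D_u E = 0$, since $U$ is parallel and $D_v E = 0$. Moreover, $D_v D_u E = R(\partial_v \phi,\partial_u \phi) E$. Therefore
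\begin{equation}\label{eq: theta}
	D_u E = E \sum_i \theta_i \dot X^i(u), \qquad \text{where} \quad \theta_i(u,v) := \int_u^v h_i(E,F)(u,r) \dd Y_r.
\end{equation}

Finally, let $O := F^{-1}E$, which is an orthogonal matrix. The signals carried by the characteristic lines are the paths $u \mapsto X^v_u$ and $v \mapsto Y^u_v$ defined by
\begin{equation}\label{eq: line signals}
	\d X^v_u := O(u,v) \dd X_u, \qquad \d Y^u_v := O(u,v)^{-1} \dd Y_v.
\end{equation}
Then $\partial_u \phi = F \dot X^v$ and $\partial_v \phi = E \dot Y^u$, so that
\begin{equation}\label{eq: development}
	\partial_u F = f(F,F) \dot X^v, \qquad \partial_v E = f(E,E) \dot Y^u.
\end{equation}
Everything is symmetric under the exchange of $(u,X,E,O)$ with $(v,Y,F,O^{-1})$. We state estimates for $X$ only and use their counterparts for $Y$ without further comment.

\subsection{A priori estimates}

We say that smooth wave maps $\phi^k$ \emph{converge on} a rectangle $J \times J'$, which may be a segment, if the following converge uniformly there: the fields $E^k$, $F^k$, $\theta^k$, the lifts of $X^{k,v}|_J$ for $v \in J'$, and the lifts of $Y^{k,u}|_{J'}$ for $u \in J$. The central estimate of the paper is~\eqref{eq: interaction} below.

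\begin{lemma}\label{lemma: local}
	There are constants $\delta \in (0,1)$ and $C_1$ such that the following holds for smooth wave maps.
	\begin{itemize}
		\item[(i)] If $\|\bZ\|_J \leq \delta$, then, for $v \in J$ and every interval $\tJ \subset J$,
		\begin{equation}\label{eq: diagonal}
			\|\bX^v\|_{\tJ} \leq (1 + C_1 \|\bZ\|_{\tJ}) \|\bZ\|_{\tJ}, \qquad \osc_{\tJ} O(\cdot,v) \leq C_1 \|\bZ\|_{\tJ}.
		\end{equation}
		\item[(ii)] Let $(u_0,v_0)$ be a corner of $J \times J'$. If $\|\bX^{v_0}\|_J \leq \delta$ and $\|\bY^{u_0}\|_{J'} \leq b$ with $b \in (0,\delta]$, then, for $v \in J'$ and every interval $\tJ \subset J$,
		\begin{equation}\label{eq: interaction}
			\begin{split}
				\|\bX^v\|_{\tJ} &\leq \big(1 + C_1 b \|\bX^{v_0}\|_{\tJ}\big) \|\bX^{v_0}\|_{\tJ}, \\
				\osc_{\tJ} O(\cdot,v) &\leq \osc_{\tJ} O(\cdot,v_0) + C_1 b \|\bX^{v_0}\|_{\tJ}.
			\end{split}
		\end{equation}
		\item[(iii)] Suppose that $\phi^k$ satisfy the hypothesis of~\textup{(i)}, that $U^k(\min J)$ converges, and that the lifts $\bZ^k$ converge uniformly with equicontinuous controls. Then $\phi^k$ converges on $J \times J$.

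		Suppose instead that $\phi^k$ satisfy the hypothesis of~\textup{(ii)} and converge on the two edges through $(u_0,v_0)$, and that the controls of $\bX^{k,v_0}$ and $\bY^{k,u_0}$ are equicontinuous. Then $\phi^k$ converges on $J \times J'$.
	\end{itemize}
\end{lemma}

\begin{proof}
	\emph{Step~1: Local solution.} In case~(i), let $\hat Z := Z/\delta$ and $\Gamma := (U,E,F)$. We insert the integral equation for $U$ into~\eqref{eq: system}, and we write each integral starting on the diagonal as the difference of two integrals starting at $\min J$. The system takes the form
	\begin{equation*}
		\Gamma = \Gamma_0 + \delta \Lambda(\Gamma),
	\end{equation*}
	where $\Gamma_0$ is constant and $\Lambda$ is composed of the operations in Lemma~\ref{lemma: calculus} for $\cV_{\hat Z}$ and $\cW_{\hat Z,\hat Z}$.

	In case~(ii), we change the frames by setting
	\begin{equation*}
		\tilde E(u,v) := E(u,v)\, O(u,v_0)^{-1}, \qquad \tilde F(u,v) := F(u,v)\, O(u_0,v).
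	\end{equation*}
	Then $\tilde E$ is parallel in $v$ and equals $U_1 := F(\cdot,v_0)$ at $v = v_0$. Likewise, $\tilde F$ is parallel in $u$ and equals $U_2 := E(u_0,\cdot)$ at $u = u_0$. With $\hat X := X^{v_0}/\delta$ and $\hat Y := Y^{u_0}/b$, we have $\partial_u \phi = \delta \tilde E\, \partial_u \hat X$ and $\partial_v \phi = b \tilde F\, \partial_v \hat Y$. Thus
	\begin{align*}
		\tilde E &= U_1(u) + b \int_{v_0}^v f(\tilde E,\tilde F) \dd \hat Y, & U_1 &= U_1(u_0) + \delta \int_{u_0}^u f(U_1,U_1) \dd \hat X, \\
		\tilde F &= U_2(v) + \delta \int_{u_0}^u f(\tilde F,\tilde E) \dd \hat X, & U_2 &= U_2(v_0) + b \int_{v_0}^v f(U_2,U_2) \dd \hat Y.
	\end{align*}
	After inserting the equations on the right into those on the left, $\Gamma := (U_1,U_2,\tilde E,\tilde F)$ solves $\Gamma = \Gamma_0 + \delta \Lambda_1(\Gamma) + b \Lambda_2(\Gamma)$. Here $\Gamma_0$ is constant, and $\Lambda_1$, $\Lambda_2$ are composed of the operations in Lemma~\ref{lemma: calculus} for $\cV_{\hat X}$, $\cV_{\hat Y}$ and $\cW_{\hat X,\hat Y}$.

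	In both cases the maps $\Lambda$, $\Lambda_1$, $\Lambda_2$ are bounded and Lipschitz on the unit ball around $\Gamma_0$, with constants independent of $\delta$ and $b$. For small $\delta$, the right-hand side is therefore a contraction of this ball with constant $\frac12$, and its fixed point satisfies $\|\Gamma - \Gamma_0\| \leq C\delta$. Since the signals are smooth and $f$ is Lipschitz, the integral equations have only one continuous solution, by Gronwall's lemma. Hence the fixed point consists of the frames defined above.

	\emph{Step~2: Estimates.} In case~(i), $O(\cdot,v) - \mathrm{Id}$ has norm at most $C\delta$ in $\cV_{\hat Z}$. Lemma~\ref{lemma: rotation} and~\eqref{eq: line signals} give~\eqref{eq: diagonal}, after undoing the dilation.

	In case~(ii), let $\tilde O := \tilde F^{-1}\tilde E$. Then
	\begin{equation}\label{eq: cocycle}
		O(u,v) = O(u_0,v)\, \tilde O(u,v)\, O(u,v_0), \qquad \d X^v_u = O(u_0,v)\, \tilde O(u,v) \dd X^{v_0}_u.
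	\end{equation}
	The frame $\tilde E$ is parallel along the edge $v = v_0$. The computation leading to~\eqref{eq: theta}, together with $D_u \tilde F = 0$, therefore gives
	\begin{equation*}
		\tilde O(u,v) = \tilde O(u_0,v) + \delta \sum_i \int_{u_0}^u (\tilde O \tilde\theta_i)(r,v) \dd \hat X^i_r, \qquad \tilde\theta_i := b \int_{v_0}^v h_i(\tilde E,\tilde F) \dd \hat Y.
	\end{equation*}
	By Step~1 and Lemma~\ref{lemma: calculus}, $\tilde O(\cdot,v) - \tilde O(u_0,v)$ has norm at most $C\delta b$ in $\cV_{\hat X}$. We apply Lemma~\ref{lemma: rotation} with $\eta = C\delta b$, noting that $\delta \|\hat{\bX}\|_{\tJ} = \|\bX^{v_0}\|_{\tJ}$. The factor $O(u_0,v)$ in~\eqref{eq: cocycle} does not depend on $u$, so it changes neither sizes nor oscillations. This proves~\eqref{eq: interaction}.

	\emph{Step~3: Convergence.} Take $b = \delta$. By Lemma~\ref{lemma: calculus}~(iv), every Picard iterate of Step~1 converges boundedly as $k \to \infty$. The $j$-th iterate is within $2^{-j}$ of the fixed point, uniformly in $k$, so the fixed points converge boundedly as well. In case~(i), $\theta$ and the lifts of $X^v$ and $Y^u$ are obtained from the fixed point by the operations of Lemma~\ref{lemma: calculus}, and hence converge.

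	In case~(ii), the same is true of $\tilde\theta$ and of the lifts of $\int \tilde O \dd X^{v_0}$ and $\int \tilde O^{-1} \dd Y^{u_0}$. We return to the original frames by means of the values of $O$ on the two edges, which converge by assumption. For $\theta$ we use the identity
	\begin{equation*}
		\theta_i(u,v) = \theta_i(u,v_0) + \sum_j O_{ji}(u,v_0)\, O(u,v_0)^{-1}\, \tilde\theta_j(u,v)\, O(u,v_0). \qedhere
	\end{equation*}
\end{proof}

We now iterate~\eqref{eq: interaction} over a grid. An \emph{$n$-grid} is a family of rectangles, called cells, of one of the following two types:
\begin{itemize}
	\item[(a)] the rectangles $J_i \times J_j$, $i \neq j$, for a partition of an interval into at most $n$ intervals $J_i$;
	\item[(b)] the rectangles $J_i \times J'_j$, for partitions of two intervals with disjoint interiors into at most $n$ intervals each.
\end{itemize}
In each cell, let $(u_0,v_0)$ be the corner nearest to the diagonal, and call the two edges through it \emph{incoming}. An incoming edge that is not an edge of another cell is an \emph{entrance}. For type~(a), the entrances are edges of the squares $J_i \times J_i$. For type~(b), they make up two sides of the big rectangle. The size of an edge $J \times \{v\}$ is $\|\bX^v\|_J$, and the size of $\{u\} \times J$ is $\|\bY^u\|_J$.

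\begin{lemma}\label{lemma: grid}
	There is a constant $c_1 > 0$ with the following property. Suppose that all entrances of an $n$-grid have size at most $\eta$, where $2\eta \leq \delta$ and $n\eta^2 \leq c_1$. Let $\tJ \times \{v\}$ be contained in a cell, and let $\tJ \times \{\bar v\}$ be its translate on the entrance that is reached by moving towards the diagonal. Then $\|\bX^v\|_{\tJ} \leq 2\|\bX^{\bar v}\|_{\tJ}$, and
	\begin{align*}
		\|\bX^v\|_{\tJ} &\leq \big(1 + C n \eta \|\bX^{\bar v}\|_{\tJ}\big) \|\bX^{\bar v}\|_{\tJ}, \\
		\osc_{\tJ} O(\cdot,v) &\leq \osc_{\tJ} O(\cdot,\bar v) + C n \eta \|\bX^{\bar v}\|_{\tJ}.
	\end{align*}
\end{lemma}

\begin{proof}
	Let $c_1 := (\log 2)/(4C_1)$. We argue by induction over the cells, moving away from the diagonal, and we treat $X$ and $Y$ simultaneously. Consider a cell, and assume the first assertion for all cells that precede it. The incoming edges of these cells and of the given cell then have size at most $2\eta$. So Lemma~\ref{lemma: local}~(ii) applies to all of them with $b = 2\eta$. At most $n$ cells are crossed between the levels $\bar v$ and $v$, and each crossing multiplies the size on $\tJ$ by at most $1 + 4C_1 \eta \|\bX^{\bar v}\|_{\tJ}$. Hence
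	\begin{equation*}
		\|\bX^v\|_{\tJ} \leq \exp\big(4C_1 n \eta \|\bX^{\bar v}\|_{\tJ}\big) \|\bX^{\bar v}\|_{\tJ}.
	\end{equation*}
	The exponent is at most $4C_1 n\eta^2 \leq \log 2$. This closes the induction and also gives the second assertion. The third follows by summing the second line of~\eqref{eq: interaction} over the crossings.
\end{proof}

\begin{theorem}\label{thm: a priori}
	There is a constant $c_0 > 0$ such that the following holds. If the data of a smooth wave map satisfy $\epsilon^2 N_\epsilon(\bZ,I) \leq c_0$ for some $\epsilon \in (0,c_0]$, then, for all $u \leq u'$ and $v \leq v'$ in $I$,
	\begin{equation*}
		|E(u',v') - E(u,v)| + |F(u',v') - F(u,v)| \leq C \epsilon^{-1} \big( \|\bZ\|_{[u,u']} + \|\bZ\|_{[v,v']} \big).
	\end{equation*}
\end{theorem}

\begin{proof}
	By symmetry, it suffices to take $v = v'$. Let $J := [u,u']$. Since the frames are bounded, we may assume that $\|\bZ\|_J \leq \epsilon$. Then $J$ belongs to a partition of $I$ into at most $n := N_\epsilon(\bZ,I) + 2$ intervals of size at most $\epsilon$. If $c_0$ is small, then by~\eqref{eq: diagonal} the entrances of the associated grid of type~(a) have size at most $\eta := 2\epsilon$, and Lemma~\ref{lemma: grid} applies. Together with~\eqref{eq: diagonal}, it shows for every $v \in I$ that
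	\begin{equation*}
		\|\bX^v\|_J \leq 4\|\bZ\|_J, \qquad \osc_J O(\cdot,v) \leq C(1 + n\eta)\|\bZ\|_J \leq C\epsilon^{-1}\|\bZ\|_J.
	\end{equation*}
	The standard estimate for rough differential equations, applied to~\eqref{eq: development}, gives $\osc_J F(\cdot,v) \leq C\|\bX^v\|_J$. Since $E = FO$, the claim follows.
\end{proof}

\subsection{Continuity of the solution map}

To pass to the limit, the number of pieces needs to be small only locally. We set $c_* := c_1/16$.

\begin{assumption}\label{assumption: count}
	$\bZ$ is a geometric rough path in $\R^{2d}$, and every point of $I$ has a neighbourhood $J$ in $I$ such that
	\begin{equation*}
		\limsup_{\epsilon \to 0} \epsilon^2 N_\epsilon(\bZ,J) < c_*.
	\end{equation*}
\end{assumption}

By~\eqref{eq: Young count}, the assumption holds for the Young lift of every continuous path of finite $q$-variation with $q < 2$, however large that variation is.

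\begin{theorem}\label{thm: continuity}
	Let $e$ be a frame, and let $\bZ$ satisfy Assumption~\ref{assumption: count}. Let $\phi^k$ be smooth wave maps whose data satisfy $e^k \to e$ and $\bZ^k \to \bZ$ in $p$-variation. Then $\phi^k$, $E^k$, $F^k$ and $\theta^k$ converge uniformly on $I \times I$. The limits depend only on $(e,\bZ)$, and they are continuous functions of $(e,\bZ)$ on the set of such data.
\end{theorem}

\begin{proof}
	\emph{Step~1: Uniform estimate.} By compactness, there is a partition $I_1,\dots,I_m$ of $I$ such that the inequality in Assumption~\ref{assumption: count} holds for each $I_i$. We claim that, for every block $I_i \times I_j$, there are a finite set $S \subset I$ and a constant $K$ such that, for all large $k$,
	\begin{equation}\label{eq: block}
		\|\bX^{k,v}\|_J \leq (1 + K\|\bZ^k\|_J)\|\bZ^k\|_J
	\end{equation}
	whenever $v \in I_j$ and $J \subset I_i$ has no interior point in $S$. The analogous bound for $Y$ is part of the claim. We use induction on $|i-j|$.

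	Let $i = j$. For small $\epsilon$, partition $I_i$ into $n \leq c_*\epsilon^{-2}$ intervals on which $\bZ$ has size at most $\epsilon$. For large $k$, the size of $\bZ^k$ on each of them is at most $2\epsilon$. By~\eqref{eq: diagonal}, the entrances of the grid of type~(a) have size at most $\eta := 4\epsilon$, and $n\eta^2 \leq c_1$. Now~\eqref{eq: diagonal} and Lemma~\ref{lemma: grid} give~\eqref{eq: block}, with $S$ the set of partition points.

	Let $i \neq j$. The two sides of the block through its corner nearest to the diagonal belong to blocks that have already been treated. So they satisfy the claim, with some $S$ and $K$. Choose $\epsilon \leq \min(1/(2K), \delta/8)$ so small that $I_i$ and $I_j$ have partitions into at most $n \leq c_*\epsilon^{-2}$ intervals of size at most $\epsilon$, none of which has an interior point in $S$. This is possible because adding the points of $S$ does not affect the limit superior. For large $k$, the entrances of the resulting grid of type~(b) have size at most $(1 + 2K\epsilon)2\epsilon \leq 4\epsilon$. Lemma~\ref{lemma: grid} applies again with $\eta = 4\epsilon$. We compose its second estimate with~\eqref{eq: block} on the entrances. Since $\|\bZ^k\|_I$ is bounded, this gives~\eqref{eq: block} on the whole block, with a larger $S$ and a larger $K$.

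	\emph{Step~2: Convergence.} There are finitely many blocks. Hence there are a finite set $S$ and $K' \geq 1$ such that, for large $k$, all $u,v \in I$, and all $J$ without interior points in $S$,
	\begin{equation*}
		\|\bX^{k,v}\|_J + \|\bY^{k,u}\|_J \leq K'\|\bZ^k\|_J.
	\end{equation*}
	Choose a partition $(J_i)$ of $I$ that includes the points of $S$ and satisfies $K'\|\bZ^k\|_{J_i} \leq \delta$ for all $i$ and all large $k$. Then Lemma~\ref{lemma: local} applies on every square $J_i \times J_i$ and on every cell $J_i \times J_j$, with equicontinuous controls. Part~(iii) of that lemma gives convergence on the squares, from left to right, and then on the cells, by induction on $|i-j|$. Since $\phi^k = \pi E^k$, this proves the first assertion.

	Interlacing two approximating sequences shows that the limits depend only on $(e,\bZ)$. Finally, given a convergent sequence of rough data, we approximate its $k$-th term, together with its solution, to within $1/k$ by smooth ones. The first assertion then gives continuity.
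\end{proof}

We call the limit $\phi$ the \emph{wave map with data} $(e,\bZ)$. It is defined on the whole domain of determinacy of $I$. As $I$ is arbitrary, data on $\R$ that satisfy Assumption~\ref{assumption: count} on every compact interval give a wave map on $\R^{1+1}$.

\begin{remark}
	Throughout, uniqueness means uniqueness among limits of smooth solutions. We do not know whether Assumption~\ref{assumption: count} can be omitted from Theorem~\ref{thm: continuity}.
\end{remark}

\section{Wave maps with Sobolev data}\label{sec: Sobolev}

Let $s \in (\frac12,1)$ and fix a point $o \in \cM$. For $z \in \cM$, let $P(z)$ be the orthogonal projection of $\R^N$ onto $T_z\cM$. The space of data is
\begin{equation*}
	\cH^s := \big\{ (\phi_0,\phi_1) \, : \, \phi_0 - o \in H^s(\R), \ \phi_0(\R) \subset \cM, \ \phi_1 \in H^{s-1}(\R), \ P(\phi_0)\phi_1 = \phi_1 \big\},
\end{equation*}
with the metric of $H^s \times H^{s-1}$. Since $s > \frac12$, multiplication maps $H^s \times H^{s-1}$ continuously into $H^{s-1}$, so $\cH^s$ is well defined and complete. We call data \emph{classical} if $\phi_0 - o$ and $\phi_1$ are smooth and compactly supported. Classical data are dense in $\cH^s$, as one sees by truncating, mollifying, and projecting back to $\cM$ and its tangent spaces.

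\begin{theorem}\label{thm: Sobolev}
	Let $\cM$ be a compact Riemannian manifold without boundary, and let $s \in (\frac12,1)$.
	\begin{itemize}
		\item[(i)] For every $T > 0$, the solution map of~\eqref{eq: WM} extends uniquely from classical data to a continuous map $\cH^s \to C([-T,T];\cH^s)$. The extensions define a continuous flow on $\cH^s$ for all $t \in \R$.
		\item[(ii)] If $\|\partial_x\phi_0\|_{H^{s-1}} + \|\phi_1\|_{H^{s-1}} \leq A$, then
		\begin{equation*}
			\|\partial_x\phi[t]\|_{H^{s-1}} + \|\partial_t\phi[t]\|_{H^{s-1}} \leq C_A (1+|t|)^{\frac{1-s}{2s-1}}, \qquad t \in \R,
		\end{equation*}
		where $C_A$ depends only on $A$, $s$ and $\cM$.
	\end{itemize}
\end{theorem}

The local solutions of~\cite{Keel1998, Machihara2010} are limits of smooth solutions, so they agree with this flow. In particular, none of them blows up.

In this section we take $p := \frac52$ and $q := 1/s \in (1,2)$, and constants may depend on $s$. For a path $\Psi$ on $\R$, a Borel set $B \subset \R$ and $\ell \in (0,1]$, let
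\begin{equation*}
	\cE_\ell(\Psi,B) := \int_B \int_0^\ell \frac{|\Psi_{x,x+r}|^2}{r^{1+2s}} \dd r \dd x, \qquad \cE_\ell(\Psi) := \cE_\ell(\Psi,\R).
\end{equation*}
By Plancherel's theorem, $\cE_\ell(\Psi)$ is comparable to $\int \min(\ell,|\xi|^{-1})^{2-2s} |\widehat{\partial_x\Psi}(\xi)|^2 \dd\xi$. Hence
\begin{equation}\label{eq: Plancherel}
	\cE_1(\Psi) \asymp \|\partial_x\Psi\|_{H^{s-1}}^2 \qquad \text{and} \qquad \cE_1(\Psi) \leq C \ell^{2s-2} \cE_\ell(\Psi).
\end{equation}
We also need the variation embedding of Friz and Victoir~\cite{Friz2006}. For every interval $J$ of length at most one, it gives
\begin{equation}\label{eq: embedding}
	\|\Psi\|_{q,J}^2 \leq C |J|^{2s-1} \iint_{J \times J} \frac{|\Psi_{x,y}|^2}{|x-y|^{1+2s}} \dd x \dd y \leq C |J|^{2s-1} \cE_1(\Psi,J).
\end{equation}

For a smooth wave map, let $\Psi^t$ be a primitive in $x$ of $(\partial_x\phi[t],\partial_t\phi[t])$. Recall that $\partial_x = \partial_u + \partial_v$ and $\partial_t = \partial_u - \partial_v$. By~\eqref{eq: signals} and~\eqref{eq: modulation},
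\begin{equation}\label{eq: slice}
	\partial_x\Psi^t(x) = L^t_+(x)\, \partial_x\Psi^0(x+t) + L^t_-(x)\, \partial_x\Psi^0(x-t),
\end{equation}
where $L^t_+(x)$ is a fixed linear function of $E(x+t,x-t)U(x+t)^\top$, and $L^t_-(x)$ is a fixed linear function of $F(x+t,x-t)U(x-t)^\top$. In particular, both matrices are bounded. The next lemma transfers Theorem~\ref{thm: a priori} to the time slices.

\begin{lemma}\label{lemma: slice}
	Consider classical data that satisfy the bound in Theorem~\ref{thm: Sobolev}~\textup{(ii)}, and let $T \geq 1$ and $|t| \leq T$. Then, for $0 < y-x \leq 1$,
	\begin{equation}\label{eq: expansion}
		\Big| \Psi^t_{x,y} - \sum_\pm L^t_\pm(x) \Psi^0_{x \pm t,y \pm t} \Big| \leq C_A T^{\frac12} \sum_\pm \|\Psi^0\|_{q,[x \pm t,y \pm t]}^2.
	\end{equation}
	Moreover, if $B^T$ denotes the $(T+1)$-neighbourhood of $B$, then, for $\ell \in (0,1]$,
	\begin{equation}\label{eq: almost conservation}
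		\cE_\ell(\Psi^t,B) \leq C \cE_\ell(\Psi^0,B^T) + C_A T \ell^{2s-1} \cE_1(\Psi^0,B^T).
	\end{equation}
\end{lemma}

\begin{proof}
	The frame $U$ solves a differential equation driven by $\phi_0$, with smooth and compactly supported coefficients. Hence $|U_{x,y}| \leq C\|\phi_0\|_{q,[x,y]}$. Indeed, this is the standard estimate for Young equations if the variation is at most one, and otherwise it holds because $U$ is bounded. By~\eqref{eq: signals}, \eqref{eq: Young} and~\eqref{eq: embedding}, it follows that
	\begin{equation}\label{eq: Z by Psi}
		\|U\|_{q,J} + \|Z\|_{q,J} \leq C_A \|\Psi^0\|_{q,J} \qquad \text{whenever } |J| \leq 1.
	\end{equation}

	Cover $I := [x-T,x+1+T]$ by at most $4T$ unit intervals $I_j$ with disjoint interiors, and let $a_j := \|\Psi^0\|_{q,I_j}$. By~\eqref{eq: embedding} we have $\sum_j a_j^2 \leq CA^2$. H\"older's inequality then gives $\sum_j a_j^q \leq C_A T^{1-q/2}$. For $\epsilon := \kappa T^{-1/2}$, we deduce from~\eqref{eq: Young count} and~\eqref{eq: Z by Psi} that
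	\begin{equation*}
		\epsilon^2 N_\epsilon(\bZ,I) \leq 4T\epsilon^2 + C_A T^{1-\frac q2} \epsilon^{2-q} = 4\kappa^2 + C_A \kappa^{2-q}.
	\end{equation*}
	Since $q < 2$, Theorem~\ref{thm: a priori} applies for some $\kappa > 0$ that does not depend on $T$ or $x$. Combining it with~\eqref{eq: Young count} and~\eqref{eq: Z by Psi}, we obtain
	\begin{equation*}
		\|L^t_+\|_{q,[x,y]} + \|L^t_-\|_{q,[x,y]} \leq C_A T^{\frac12} \sum_\pm \|\Psi^0\|_{q,[x \pm t,y \pm t]}.
	\end{equation*}
	Young's inequality, applied to~\eqref{eq: slice}, now gives~\eqref{eq: expansion}.

	Next, let $r \in (0,1]$. We apply the second bound in~\eqref{eq: embedding} to one factor $\|\Psi^0\|^2$, and the first bound and Fubini's theorem to the other. This yields
	\begin{equation*}
		\int_B \|\Psi^0\|^4_{q,[x \pm t,x \pm t+r]} \dd x \leq C A^2 r^{4s-2} \cdot r\, \cE_1(\Psi^0,B^T).
	\end{equation*}
	We square~\eqref{eq: expansion} with $y = x+r$, divide by $r^{1+2s}$, and integrate. As $s > \frac12$, the remaining integral $\int_0^\ell r^{2s-2} \dd r$ equals $C\ell^{2s-1}$, and~\eqref{eq: almost conservation} follows.
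\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Sobolev}]
	\emph{Step~1: A priori estimate.} Consider classical data, and let $T := 1+|t|$. In~\eqref{eq: almost conservation} we take $B = \R$ and $\ell := T^{-1/(2s-1)}$, which gives $\cE_\ell(\Psi^t) \leq C_A$. By~\eqref{eq: Plancherel}, we get $\cE_1(\Psi^t) \leq C_A T^{(2-2s)/(2s-1)}$. This is~(ii) for classical data.

	\emph{Step~2: Local convergence.} Let classical data $(\phi_0^k,\phi_1^k)$ converge in $\cH^s$, and fix $T \geq 1$. By~\eqref{eq: embedding}, the paths $\Psi^{k,0}$ converge in $q$-variation on compact intervals. Choose the frames so that $U^k(0)$ converges. By the continuity of Young equations and Young integrals, $U^k$ and $Z^k$ converge in $q$-variation on compact intervals. Hence the lifts $\bZ^k$ converge in $p$-variation, and their limit satisfies Assumption~\ref{assumption: count}. By Theorem~\ref{thm: continuity}, the matrices $L^{k,t}_\pm(x)$ converge locally uniformly in $(t,x)$.

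	Sum~\eqref{eq: expansion} over a partition of $[x,y]$ of mesh at most $\ell$, where $y - x \leq 1$. By~\eqref{eq: embedding} and superadditivity, the total error is at most $C_A T^{1/2} \ell^{(s-1/2)(2-q)}$, uniformly in $k$. For a fixed number of partition points, the Riemann sums converge as $k \to \infty$. Therefore $\Psi^{k,t}_{x,y}$ converges locally uniformly in $(t,x,y)$.

	\emph{Step~3: Convergence in $\cH^s$.} Since $\partial_x\Psi^{k,0}$ converges in $H^{s-1}$, we have
	\begin{equation*}
		\lim_{\ell \to 0} \sup_k \cE_\ell(\Psi^{k,0}) = 0 \qquad \text{and} \qquad \lim_{\rho \to \infty} \sup_k \cE_1(\Psi^{k,0},\{|x| > \rho\}) = 0.
	\end{equation*}
	By~\eqref{eq: almost conservation}, the same holds for $\Psi^{k,t}$, uniformly in $|t| \leq T$. Thus, in the integral defining $\cE_1(\Psi^{k,t} - \Psi^{l,t})$, the regions $r \leq \ell$ and $|x| > \rho$ contribute arbitrarily little, uniformly in $k$, $l$ and $t$. On the remaining compact region, the integrand tends to zero uniformly as $k,l \to \infty$, by Step~2. Hence $(\partial_x\phi^k,\partial_t\phi^k)$ is a Cauchy sequence in $C([-T,T];H^{s-1})$. Integrating in time shows that $\phi^k - o$ is a Cauchy sequence in the same space, and therefore also in $C([-T,T];H^s)$.

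	So the solutions converge along every convergent sequence of classical data. As these data are dense, the solution map has a unique continuous extension. The flow property and the bound~(ii) pass to the limit.
\end{proof}

\section{Application to wave maps with semimartingale data}\label{sec: semimartingale}

A semimartingale with non-zero quadratic variation does not have finite $q$-variation for any $q < 2$. We show that it nevertheless satisfies Assumption~\ref{assumption: count}.

Let $I = [0,L]$, with $L > 0$ arbitrary. Let $Z = (X,Y)$ be a continuous semimartingale in $\R^{2d}$ with respect to a filtration $(\cF_x)_{x \in I}$ satisfying the usual conditions, and let $e$ be an $\cF_0$-measurable frame. No independence of $X$ and $Y$ is assumed. Fix a smooth non-decreasing function $\chi \colon [0,1] \to [0,1]$ that equals $0$ near $0$ and $1$ near $1$. With $x_i := iL/k$, we define smooth approximations by
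\begin{equation*}
	Z^k_x := Z_{x_i} + \chi\big(k(x-x_i)/L\big) Z_{x_i,x_{i+1}}, \qquad x \in [x_i,x_{i+1}].
\end{equation*}

We use two results from~\cite[Chapter~14]{Friz2010}, both valid for every $p > 2$. First, the Stratonovich lift $\bZ$ is almost surely a geometric rough path, and the lifts of the piecewise linear interpolations converge to it in $p$-variation, in probability. The paths $Z^k$ are reparametrizations of these interpolations within each interval $[x_i,x_{i+1}]$. Their lifts thus converge uniformly and are bounded in $p'$-variation for $2 < p' < p$, so that $\bZ^k \to \bZ$ in probability, by interpolation. Second, the lift of a continuous local martingale $M$ satisfies the Burkholder--Davis--Gundy inequality
\begin{equation}\label{eq: BDG}
	\mathbb{E}\big[\|\mathbf{M}\|_I^{2p}\big] \leq C\, \mathbb{E}\big[\langle M \rangle_I^p\big],
\end{equation}
where $\langle M \rangle_J$ is the increment over $J$ of the trace of the bracket.

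By~\eqref{eq: modulation} and~\eqref{eq: theta}, a smooth wave map satisfies
\begin{equation}\label{eq: G}
	\partial_u (E\,\mathbf{e}_j) = \sum_i G_{ij} \dot X^i(u),
\end{equation}
where $G_{ij}$ is a fixed smooth function of $(E,\theta)$. We use the same function to define $G_{ij}$ for rough data.

\begin{theorem}\label{thm: semimartingale}
	Let $\phi^k$ be the smooth wave map with data $(e,Z^k)$.
	\begin{itemize}
		\item[(i)] Almost surely, $\bZ$ satisfies Assumption~\ref{assumption: count}. Hence the wave map $\phi$ with data $(e,\bZ)$ exists on all of $I \times I$, and $\phi^k \to \phi$ uniformly, in probability.
		\item[(ii)] Let $t \in (0,L/2)$. Then $\int_t^x \partial_t\phi^k[t](y) \dd y$ converges in probability, uniformly in $x \in [t,L-t]$, to
		\begin{equation*}
			2\int_{2t}^{x+t} E(u,u-2t) \dd X_u + \sum_{i,j} \int_{2t}^{x+t} G_{ij}(u,u-2t) \dd\langle X^i,X^j \rangle_u - \phi[t](x) + \phi[t](t),
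		\end{equation*}
		where the first integral is an It\^o integral. The symmetric statement holds for $t < 0$.
	\end{itemize}
\end{theorem}

\begin{proof}
	\emph{(i)} Write $Z = M + V$, where $M$ is a continuous local martingale and $V$ is continuous and of finite variation. Fix a deterministic interval $J \subset I$, and let $\epsilon = 2^{-m}$. Let $\tau_0 := \min J$. Let $\tau_{j+1}$ be the first time after $\tau_j$ at which $\langle M \rangle$ has increased by $\epsilon^2$, or the variation of $V$ has increased by $\epsilon$, or $\max J$ is reached. These times cut $J$ into
	\begin{equation*}
		\nu \leq 1 + \epsilon^{-2}\langle M \rangle_J + \epsilon^{-1}\|V\|_{1,J}
	\end{equation*}
	intervals. On any interval, the size of $\bZ$ is at most a constant times the sum of the size of $\mathbf{M}$ and the variation of $V$. The conditional form of~\eqref{eq: BDG} therefore shows that
	\begin{equation*}
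		\xi_j := 1 + \epsilon^{-p}\|\bZ\|^p_{[\tau_j,\tau_{j+1}]} \qquad \text{satisfies} \qquad \mathbb{E}[\xi_j^2 \,|\, \cF_{\tau_j}] \leq C_2^2,
	\end{equation*}
	for a constant $C_2$. Hence
	\begin{equation*}
		N_\epsilon(\bZ,J) \leq \sum_{j<\nu} \xi_j \leq C_2 \nu + S_\nu, \qquad \text{where} \quad S_l := \sum_{j<l} \big(\xi_j - \mathbb{E}[\xi_j \,|\, \cF_{\tau_j}]\big).
	\end{equation*}
	For every integer $K$, Doob's inequality gives $\mathbb{E}[\max_{l \leq K\epsilon^{-2}} (\epsilon^2 S_l)^2] \leq CK\epsilon^2$, which is summable in $m$. Since $\epsilon^2\nu$ is almost surely bounded, it follows that $\epsilon^2 S_\nu \to 0$ almost surely. As $N_\epsilon$ is monotone in $\epsilon$, we conclude that, almost surely,
	\begin{equation*}
		\limsup_{\epsilon \to 0} \epsilon^2 N_\epsilon(\bZ,J) \leq 4C_2 \langle M \rangle_J.
	\end{equation*}
	This holds simultaneously for all $J$ whose endpoints are rational multiples of $L$. Since $\langle M \rangle$ is continuous, Assumption~\ref{assumption: count} follows. Applying Theorem~\ref{thm: continuity} along almost surely convergent subsequences shows that $\phi^k$, $E^k$ and $G^k$ converge uniformly, in probability.

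	\emph{(ii)} By~\eqref{eq: modulation}, the velocity is $E\dot X(x+t) - F\dot Y(x-t)$. The second term is anticipating, because $F(x+t,x-t)$ depends on the data up to $x+t$. In the spirit of~\cite[Proposition~4.2]{Kwossek2024}, we eliminate it by an identity, namely $\partial_t\phi = 2\partial_u\phi - \partial_x\phi$. It remains to find the limit of $\int E^k(u,u-2t) \dd X^k_u$.

	Let $L/k < 2t$ and $\Delta_l := X_{x_l,x_{l+1}}$. By~\eqref{eq: G}, the integral over $[x_l,x_{l+1}]$ equals
	\begin{equation*}
		H^k_l \Delta_l + \sum_{i,j} \int_{x_l}^{x_{l+1}} \int_{x_l}^u G^k_{ij}(r,u-2t) \dd X^{k,i}_r \dd X^{k,j}_u,
	\end{equation*}
	where $H^k_l$ is an average of $E^k(x_l,u-2t)$ over $u \in [x_l,x_{l+1}]$. Since $u-2t \leq x_l$, these frames depend only on $e$ and on $Z^k$ restricted to $[0,x_l]$. Thus $H^k_l$ is bounded and $\cF_{x_l}$-measurable. The step processes with values $H^k_l$ converge uniformly in probability to $E(u,u-2t)$. Consequently, the sums of $H^k_l\Delta_l$ converge to the It\^o integral $\int E(u,u-2t) \dd X_u$, uniformly in probability.

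	On $[x_l,x_{l+1}]$ the path $X^k$ moves monotonically along a straight segment, and $G^k$ converges uniformly to the continuous field $G$. So the double integral equals
	\begin{equation*}
		\tfrac12 G_{ij}(x_l,x_l-2t)\, \Delta_l^i \Delta_l^j + o(1)|\Delta_l|^2,
	\end{equation*}
	where $o(1)$ tends to zero in probability, uniformly in $l$. The sums of these terms converge to $\frac12\int G_{ij}(u,u-2t) \dd\langle X^i,X^j \rangle_u$, uniformly in probability. The two incomplete intervals at the ends contribute at most $C\max_l|\Delta_l|$, which tends to zero.
\end{proof}

\begin{remark}
	The frame $E(u,u-2t)$ is also driven by the delayed signal $Y_{u-2t}$. Still, no bracket between $X$ and $Y$ appears in~\textup{(ii)}, even when they are correlated. This reflects the fact that a continuous martingale and its delayed version have zero covariation, see~\cite[Lemma~4.1]{Kwossek2024}.
\end{remark}

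\appendix

\section{Local estimates for controlled paths}\label{sec: appendix}

In this appendix, all driving paths are smooth and have size at most one. Consider sequences $X^k$ and $Y^k$ whose lifts converge uniformly and whose controls are equicontinuous. We say that $g^k \in \cW_{X^k,Y^k}$ \emph{converges boundedly} if the norms $\|g^k\|$ are bounded and all four components of $g^k$ converge uniformly. The same term is used for controlled paths in one variable.

\begin{lemma}\label{lemma: calculus}
	The following holds, with constants that do not depend on the driving paths.
	\begin{itemize}
		\item[(i)] Products, and compositions with a given smooth function, are bounded and Lipschitz on bounded subsets of $\cV_X$ and of $\cW_{X,Y}$.
		\item[(ii)] The maps $g \mapsto \int_{u_0}^u g \dd X^i$ and $g \mapsto \int_{v_0}^v g \dd Y^j$ are bounded linear operators on $\cW_{X,Y}$, and on $\cV_X$ and $\cV_Y$, respectively.
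		\item[(iii)] The inclusions of $\cV_X$ and $\cV_Y$ into $\cW_{X,Y}$, as functions of one variable, are bounded. So are the restrictions $g \mapsto g(\cdot,v)$ and $g \mapsto g(u,\cdot)$. If $X = Y$, then so is the restriction to the diagonal, from $\cW_{X,X}$ to $\cV_X$.
		\item[(iv)] The operations in \textup{(i)--(iii)} preserve bounded convergence.
	\end{itemize}
\end{lemma}

\begin{proof}
	\emph{(i)} We recall two facts on controlled paths with values in a Banach space $B$, see~\cite[Chapter~7]{Friz2020}. A bounded product on $B$ induces a bounded product on $\cV_X(J;B)$, by the Leibniz rule. A $C^2$-map on $B$ that is bounded on bounded sets, together with its first two derivatives, maps bounded sets of controlled paths to bounded sets, by the chain rule.

	Let $\varphi$ be a smooth function on a Euclidean space. Taking $B$ finite-dimensional, we see that $\varphi$ and all its derivatives act boundedly on bounded subsets of the algebra $\cV_Y$. Taylor's formula then gives
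	\begin{equation*}
		\|\varphi(g+\tilde g) - \varphi(g) - \mathrm{D}\varphi(g)\tilde g\| \leq C\|\tilde g\|^2
	\end{equation*}
	on bounded sets. By induction, $g \mapsto \varphi(g)$ is a smooth map on $\cV_Y$, with all derivatives bounded on bounded sets. We may thus apply the two facts again with $B = \cV_Y$. It follows that $\cW_{X,Y}$ has a bounded product and that smooth functions map its bounded sets to bounded sets. The Lipschitz property follows from the identity
	\begin{equation*}
		\varphi(g) - \varphi(\tilde g) = \int_0^1 \mathrm{D}\varphi\big(\tilde g + \lambda(g - \tilde g)\big) \dd\lambda \, (g - \tilde g).
	\end{equation*}

	\emph{(ii)} By~\eqref{eq: sewing}, integration is bounded on $\cV_X(J;B)$ for every $B$, with the integrand as the Gubinelli derivative of the integral. Taking $B = \cV_Y$ gives the claim for the variable $u$. Integration in $v$ is a bounded linear operator on $\cV_Y$, and hence acts boundedly on $\cV_X(J;\cV_Y)$.

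	\emph{(iii)} Only the diagonal requires an argument. For $x \leq y$, the increment $g(y,y) - g(x,x)$ equals
	\begin{equation*}
		g^1(x,x) X_{x,y} + g^2(y,x) X_{x,y} + O\big(\|g\|\, w(x,y)^{\frac2p}\big).
	\end{equation*}
	The increments of $g^1$ and $g^2$ in either variable are at most $C\|g\|\, w^{1/p}$. Hence the restriction is controlled, with derivative $(g^1 + g^2)(x,x)$.

	\emph{(iv)} Except for the integrals, each component of the result is a continuous function of pointwise values of the components of the arguments. For integration in $u$, we need the convergence of $\int g^k \dd X^k$ and $\int (g^k)^2 \dd X^k$, where $(g^k)^2$ is the Gubinelli derivative in $v$. For fixed $v$, both integrands are uniformly bounded in $\cV_{X^k}$. Their compensated Riemann sums along a fixed partition $\mathcal{P}$ converge uniformly as $k \to \infty$. By~\eqref{eq: sewing}, these sums differ from the integrals by at most $C\max_{[x,y] \in \mathcal{P}} w^k(x,y)^{3/p-1}$, which is uniformly small for fine partitions. Integration in $v$ is treated in the same way.
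\end{proof}

The last lemma shows that a nearly constant rotation nearly preserves the size. It is essential that the leading constant in its estimate is exactly one.

\begin{lemma}\label{lemma: rotation}
	Let $\|\bZ\|_J \leq 1$, and let $X$ consist of $d$ of the components of $Z$. Let $O$ be a path of orthogonal matrices such that, for some constant matrix $Q$, the path $O - Q$ has norm at most $\eta \leq 1$ in $\cV_Z$. Then $W := \int O \dd X$ satisfies, for every interval $\tJ \subset J$,
	\begin{equation*}
		\|\mathbf{W}\|_{\tJ} \leq (1 + C\eta\|\bZ\|_{\tJ})\|\bZ\|_{\tJ}, \qquad \osc_{\tJ} O \leq C\eta\|\bZ\|_{\tJ}.
	\end{equation*}
\end{lemma}

\begin{proof}
	The second estimate is immediate from the definition of the norm. For the first, fix $x < y$, write $w = w(x,y)$, and let $\Theta_r := \int_x^r O_{x,z} \dd X_z$. The controlled paths $O_{x,\cdot}$ and $\Theta$ have norm at most $C\eta$. By~\eqref{eq: sewing},
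	\begin{equation*}
		|W_{x,y} - O_x X_{x,y}| = |\Theta_y| \leq C\eta\, w^{\frac2p}.
	\end{equation*}
	For the iterated integrals, we have
	\begin{equation*}
		\mathbb{W}_{x,y} - (O_x \otimes O_x)\mathbb{X}_{x,y} = \int_x^y \Theta_r \otimes O_r \dd X_r + \int_x^y O_x X_{x,r} \otimes O_{x,r} \dd X_r.
	\end{equation*}
	Both integrands have norm at most $C\eta$, and both vanish at $r = x$ together with their Gubinelli derivatives. By~\eqref{eq: sewing}, the right-hand side is thus at most $C\eta\, w^{3/p}$ in norm. Since $O_x$ is orthogonal, $p > 2$, $|Z_{x,y}| \leq w^{1/p}$ and $|\ZZ_{x,y}| \leq w^{2/p}$, the mean value theorem gives
	\begin{equation*}
		|W_{x,y}|^p + |\mathbb{W}_{x,y}|^{\frac p2} \leq |Z_{x,y}|^p + |\ZZ_{x,y}|^{\frac p2} + C\eta\, w^{1+\frac1p}.
	\end{equation*}
	Summing over a partition of $\tJ$ and using superadditivity, we obtain $\|\mathbf{W}\|_{\tJ}^p \leq (1 + C\eta\|\bZ\|_{\tJ})\|\bZ\|_{\tJ}^p$, which implies the claim.
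\end{proof}

\end{document}
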